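\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Oo}{\mathcal O}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\bG}{\mathbf G}
\newcommand{\tG}{\widetilde G}
\newcommand{\tX}{\widetilde X}
\newcommand{\gc}{\gamma_{\rm cl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title{A multifractal Weyl law for chaotic scattering on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

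The subject of this paper is the number of scattering resonances in a strip of given width, for surfaces with a fractal hyperbolic trapped set. For almost every random smooth conformal perturbation of such a surface, we determine the exponent of the counting function as a function of the width. It jumps to the information dimension at half the classical escape rate. In general it reaches the value predicted by the fractal Weyl law only at a second, deeper, threshold.

Let $(X,g)$ be a complete, connected, oriented, noncompact surface of negative curvature with noncyclic fundamental group. We assume that outside a compact set it is a finite union of hyperbolic ends
\[
[\tau_0,\infty)_\tau\times(\RR/\ell_k\mathbb Z)_y,\qquad g=d\tau^2+\cosh^2\!\tau\,dy^2,\qquad \tau_0>0,
\]
and we write $X_1=X\setminus\{\tau>\tau_0+1\}$. For a small real $q\in C_c^\infty(X)$ put $g_q=(1+q)g$. The resonances of $g_q$ are the poles of the meromorphic continuation of $(\Delta_{g_q}-\frac14-\lambda^2)^{-1}$ from the upper half plane \cite{GZ1}, where $\Delta\ge0$. The multiplicity $m_R(\lambda)$ is the rank of the residue, and
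\[
N(\alpha,r)=\sum_{\Im\lambda\ge-\alpha,\ 1\le|\lambda|\le r}m_R(\lambda).
\]

The trapped set $\cK$ of the geodesic flow of $g_q$ is hyperbolic and topologically one dimensional. For an invariant probability measure $\nu$ on $\cK$, let $H(\nu)$ be its entropy and $\Lambda(\nu)$ its mean positive Lyapunov exponent. Put
\[
\gc=\min_\nu\,(\Lambda(\nu)-H(\nu))>0,\qquad \mu=\max_\nu H(\nu)/\Lambda(\nu).
\]
Then $\gc$ is the classical escape rate, and $\cK$ has dimension $2\mu+1$. For $\alpha\ge\gc/2$ we define
\begin{equation}\label{eq:m}
m(\alpha)=\max\Big\{\frac{H(\nu)}{\Lambda(\nu)}\;:\;\Lambda(\nu)-H(\nu)\le2\alpha\Big\}.
\end{equation}

The metric is drawn once, independently of the frequency. Fix $\chi\in C_c^\infty(X;[0,1])$ equal to $1$ near $X_1$. For each $j\ge1$ fix a nonnegative partition of unity $(\chi_{j,i})_{i\le C4^j}$ on $\supp\chi$, with supports of diameter at most $2^{-j}$, bounded overlap, and $\|\chi_{j,i}\|_{C^k}\le C_k2^{jk}$. Let
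\begin{equation}\label{eq:q}
q=\eps_0\sum_{j,i}2^{-jK_j}\,\omega_{j,i}\,f_{j,i},\qquad f_{j,i}=\chi\chi_{j,i},
\end{equation}
where the $\omega_{j,i}$ are independent and uniform on $[-1,1]$, and the integers $K_j$ satisfy
\begin{equation}\label{eq:K}
11\le K_1\le K_2\le\cdots,\qquad K_j\to\infty,\qquad K_{2j}\le K_j+1 .
\end{equation}
Every such $q$ is smooth, and $q\to0$ in $C^\infty$ as $\eps_0\to0$.

\begin{thm}\label{th:1}
There is a sequence $K_j^*\to\infty$, depending only on $g$ and the $f_{j,i}$, with the following property. Suppose that $\eps_0$ is small, that \eqref{eq:K} holds, and that $K_j\le K_j^*$ for large $j$. Then almost surely the following statements hold for $g_q$ and for all $\alpha>0$.

{\rm(i)} If $\alpha<\gc/2$, only finitely many resonances have $\Im\lambda\ge-\alpha$.

{\rm(ii)} If $\alpha\ge\gc/2$, then
\[
\sum_{\Im\lambda\ge-\alpha,\ r\le|\lambda|\le r+1}m_R(\lambda)=\Oo(r^{m(\alpha)+0}).
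\]

{\rm(iii)} If $\alpha>\gc/2$, then
\[
\lim_{r\to\infty}\frac{\log N(\alpha,r)}{\log r}=1+m(\alpha).
\]
\end{thm}

The function $m$ can be read off from the pressure $P(s)=\max_\nu(H-s\Lambda)$. The maximum is attained at a unique ergodic measure $\nu_s$ \cite{BR}, with $\Lambda_s=-P'(s)$ and $H_s=P(s)+s\Lambda_s>0$. We have $P(\mu)=0$ and $P(1)=-\gc$, and
\begin{equation}\label{eq:par}
m\big(\tfrac12(\Lambda_s-H_s)\big)=H_s/\Lambda_s,\qquad \mu\le s\le1.
\end{equation}
Indeed, for $\mu<s<1$ the inequalities $H\le P(s)+s\Lambda$ and $H/\Lambda>H_s/\Lambda_s$ force $\Lambda>\Lambda_s$, and then $\Lambda-H>\Lambda_s-H_s$. The endpoints are immediate. So $m$ is continuous,
\[
m(\gc/2)=1-\gc/\Lambda_1,\qquad m(\alpha)=\mu\iff\alpha\ge\alpha_*:=\tfrac12(1-\mu)\Lambda_\mu ,
\]
and the first of these numbers is the partial information dimension of Kantz and Grassberger \cite{KG}.

Suppose that two closed geodesics have different Lyapunov exponents, which is an open condition. Then $P''>0$, so $\alpha_*>\gc/2$ and $m$ is strictly increasing on $[\gc/2,\alpha_*]$. The theorem then says that resonances accumulate at every depth between $\gc/2$ and $\alpha_*$, each depth with its own exponent. Those near depth $\gc/2$ form a vanishing proportion of the resonances in any wider strip.

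Upper bounds in terms of $\mu$ go back to Sj\"ostrand \cite{Sj1}. The bound $\Oo(r^{\mu+0})$ in (ii) was proved for several convex obstacles by Nonnenmacher, Sj\"ostrand and Zworski \cite{NSZ}, whose paper is our starting point, and in the present setting by Datchev and Dyatlov \cite{DD}. The computations of Lu, Sridhar and Zworski \cite{LSZ} suggested that $N(\alpha,r)\sim C(\alpha)r^{1+\mu}$ and that resonances cluster at depth $\gc/2$. Their plot of the exponent against $2\alpha/\gc$ is reproduced in \cite[Fig.~1]{NSZ}, and \eqref{eq:m} is the limit of that curve for our surfaces. The exponent $1-\gc/\Lambda_1$ appears in the heuristics of Schomerus and Tworzyd{\l}o \cite{ST}, and a dependence of the exponent on the strip was proposed by Novaes \cite{No}.

Improved upper bounds at depths less than $\gc/2$ were found by Naud \cite{Na}, Dyatlov \cite{Dy} and Vacossin \cite{Vac}, and recently by Cunningham \cite{Cu} and Soares \cite{So}. Large deviation upper bounds for damped waves are due to Anantharaman \cite{An}. Tao \cite{Ta} showed that every surface of our class has some essential gap. The value $\gc/2$ is the one conjectured in constant curvature by Jakobson and Naud \cite{JN}; see also \cite{FW}. Much less has been published on lower bounds. The general bound in strips for hyperbolic surfaces is sublinear \cite{GZ2}, and the fractal exponent was obtained for a Walsh model in \cite{NZ}.

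The theorem gives exponents and not the constant $C(\alpha)$. It says nothing about an individual metric, such as one of constant curvature. It does not cover obstacles, for which we have no analogue of Lemma \ref{l:base}.

We now outline the proof. At frequency $1/h$ the Green function is a sum over geodesics. Averaging over the metric removes almost all interference between geodesics of length $T\log(1/h)$, for any $T$. For the upper bound, we cut each geodesic into blocks with unstable Jacobian $1/h$. Geodesics containing a block from a small class contribute an operator of small rank, and the others contribute an operator of small norm.

For the lower bound, we first prove a resolvent estimate in strips, using the fact that the second variation of a determinant involves the square of the Green function. As in resonance expansions \cite{TZ}, few resonances would then make the long time propagator nearly of low rank. The same would be true of its averages along a line of metrics. A suitable average selects the geodesics which are typical for $\nu_s$, and a comparison of two Schatten norms shows that its rank is large. The use of complex symmetry with random multiplicative perturbations comes from Sj\"ostrand \cite{Sj2}, and the use of analytic dependence on parameters for generic lower bounds from Christiansen \cite{Ch}.

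In \S\ref{pr} we collect geometric facts and parametrices, and \S\ref{av} contains the averaging lemma. Parts (i) and (ii) are proved in \S\ref{up}. The resolvent estimate is in \S\ref{re}, the selecting weights are built in \S\ref{we}, and part (iii) is proved in \S\ref{lo}. The appendix contains an approximation result for functions on the trapped set.

\section{Preliminaries}\label{pr}

All functions $q$ are supported in $\supp\chi$ and satisfy $\|q\|_{C^{10}}\le\eps_1$. Here $\eps_1$ is so small that the curvature of $g_q$ lies between two negative constants and the circles $\tau={\rm const}$ are strictly convex. Geometric constants are uniform in $q$. We take $\eps_0$ so small that \eqref{eq:q} and its partial sums have norm at most $\eps_1/2$. We write $L=\log(1/h)$, and $\|\cdot\|_p$ for Schatten norms.

\subsection{Words and geodesics}
The group $\Gamma=\pi_1(X)$ is free. We fix a basis, identify elements with reduced words, and write $\gamma_1\cdot\gamma_2$ for a product without cancellation. Let $d$ be the distance of $g_q$ on the universal cover $\tX$. The preimage $\tX_1$ of $X_1$ is strictly convex. Fix a short arc $\cI\subset\partial X_1$, identify it with one of its lifts, and fix $o\in\cI$.

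Let $Y(x,y)$ be the length at $y$ of the normal Jacobi field along $[x,y]$ which vanishes at $x$ with unit derivative. Put
\[
\ell(\gamma)=d(o,\gamma o),\qquad J(\gamma)=1+Y(o,\gamma o).
\]
We use the following standard consequences of the Morse lemma, bounded distortion and the thermodynamic formalism \cite{BR,PPS}. In them $x,y$ are at bounded distance from $o$, and $u$ is a Lipschitz function on $X$.

\begin{itemize}
\item[(G1)] The segment $[y,(\gamma_1\cdot\gamma_2)x]$ passes within $\Oo(1)$ of $\gamma_1o$. The number of letters of $\gamma$ is comparable to $\ell(\gamma)$ and to $\log J(\gamma)$.
\item[(G2)] The quantities $\ell(\gamma)$, $\log J(\gamma)$ and $\int_{[o,\gamma o]}u$ are invariant under inversion, and additive up to $\Oo(1)$ on products $\gamma_1\cdot\gamma_2$. They change by $\Oo(1)$ if $[o,\gamma o]$ is replaced by $[y,\gamma x]$. For $\ell(\gamma)=\Oo(L)$, they change by $o(1)$ if $q$ changes by $\Oo(h^{1/4})$ in $C^{10}$.
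\item[(G3)] If $[x,z]$ passes within $\Oo(1)$ of $\gamma o$, the angle at $x$ between $z$ and $\gamma o$ is $\Oo(1/J(\gamma))$.
\item[(G4)] Let $\Psi(\gamma)=\int_{[o,\gamma o]}u-\log J(\gamma)$ and $\cP=\max_\nu(H-\Lambda+\int u\,d\nu)$. For a fixed large $C_0$, the sum $Z(s)=\sum_{s\le\ell(\gamma)\le s+C_0}e^{\Psi(\gamma)}$ is comparable to $e^{\cP s}$ for $s\geq 0$.
\end{itemize}

\subsection{The Green function on the cover}
Put $E=\lambda^2+\frac14$ and
\[
G(\lambda)=G_q(\lambda)=(\Delta_g-E(1+q))^{-1}.
\]
The resolvent of $g_q$ is $G(\lambda)(1+q)$, and the kernel of $G$ is symmetric. Let $\tG$ be the corresponding kernel on $\tX$. Fix $\beta\ge3$ much larger than the growth rates of $\Gamma$ and of balls in $\tX$. For $\Im\lambda=\beta$ we have $G(x,y)=\sum_\gamma\tG(\gamma x,y)$. By finite propagation speed, $|\tG|\le C|\lambda|^Ce^{-(\beta-1)d}$ for $d\ge1$.

Fix $0<\kappa\le1/100$ and constants $C_k$. We call $q$ \emph{admissible} if $\|q\|_{C^{10+k}}\le C_kh^{-\kappa k}$ for all $k$. An error is \emph{negligible} if it is $\Oo(h^N)$, where $N$ may be taken arbitrarily large once the other parameters are fixed. Sums of negligible errors over words of length $\Oo(L)$ are negligible.

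We need the Hadamard parametrix, as in \cite{Be}, with bounds that hold for every multiple of the Ehrenfest time.

\begin{lem}\label{l:had}
Fix $T$, and let $q$ be admissible. For $d(x,y)\le TL$ there is a kernel $G^H(\lambda;x,y)$, holomorphic for $h\Re\lambda\in[\frac12,3]$, $|\Im\lambda|\le L$, such that $\tG-G^H$ is negligible on $\Im\lambda=\beta$, together with its first derivatives where $d>1$. For $d<1$ we have $G^H=\Oo(e^{|\Im\lambda|}(1+|\log d|))$. For $d\ge1$,
\[
G^H=e^{i\lambda d}a,\qquad a=c_0\lambda^{-1/2}Y^{-1/2}(1+\Oo(h^{1/2})),\quad c_0\neq0,
\]
and $\lambda^{1/2}a$ is a polynomial in $1/\lambda$.

If $q$ is replaced by $q+\zeta f$, with $\|f\|_{C^k}\le C_kh^{-\kappa k}$ and $|\zeta|\le h^{1/3}$, then the derivatives of order $k\ge1$ in $(x,y,\zeta)$ of $d$, $\log Y$ and $\lambda^{1/2}Y^{1/2}a$ are $\Oo(h^{-10\kappa k})$ for $d\ge1$.
\end{lem}

\begin{proof}
Let $c(\sigma)$, $0\le\sigma\le1$, be the geodesic from $x$ to $y$, and freeze $M=(1+d)^2h^{-\kappa}$ at the point considered. The first derivatives of $c$ in $x,y$ are Jacobi fields. They are bounded, since their length is convex. Any other covariant derivative $V$ of $c$ in $(x,y,\zeta)$ solves the Jacobi equation with bounded boundary values, and with a right hand side $F$ made of lower derivatives of $c$ and derivatives of the metric. In arc length $|V|''\ge-|F|$, so
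\[
\sup(|V|+|V'|)\le C+C(1+d)^2\sup|F| .
\]
By induction, the derivatives of order $k\ge1$ of $c(\sigma)$ and of its direction, in the variables $(x,y,M^2\zeta)$, are $\Oo(M^{k-1})$. Composition with $c(\sigma)$ therefore preserves estimates in which each derivative costs $M^3$.

Let $\Theta=Y/d$ and $\Delta=\Delta_{g_q}$. The Hadamard coefficients are $\Theta^{-1/2}v_l$, where $v_0=1$ and
\begin{gather*}
\log\Theta=-\int_0^1\big(2+\tfrac12\Delta(d^2)\big)(x,c(\sigma))\,\frac{d\sigma}\sigma,\\
v_l=-\int_0^1\sigma^{l-1}\big(\Theta^{1/2}(\Delta-\tfrac14)\Theta^{-1/2}v_{l-1}\big)(x,c(\sigma))\,d\sigma .
\end{gather*}
In the same variables, $\partial^k\log\Theta=\Oo(M^{3k})$ for $k\geq1$, and $\partial^kv_l=\Oo(M^{6l+3k})$.

Apply $\Delta-E$ to $\Theta^{-1/2}\sum_{l\le n}c_lv_l\,(d/\lambda)^lH^{(1)}_l(\lambda d)$, as in \cite[\S17.4]{Ho}. For $\Im\lambda=\beta$ the result is the delta function plus $\Oo(h^{n/2}(1+d)^{Cn}e^{-\beta d})$. For large $n$ this error is negligible in $L^2\cap L^\infty$. The spectral theorem and elliptic estimates show that the sum differs negligibly from $\tG$ in $C^1$. For $d\ge1$ we replace the Hankel functions by long partial sums of their asymptotic series.
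\end{proof}

\subsection{The ends}
Each end embeds in a plane with a metric $d\tau^2+\varphi(\tau)^2dy^2$, $\varphi'>0$, which is nontrapping. Let $R_0(\lambda)$ be the resolvent on the disjoint union of these planes. By Vasy's nontrapping estimate \cite{Va}, for every $A$ the cutoff resolvent is holomorphic and $\Oo(|\lambda|^{-1})$ on $L^2$ when $|\Im\lambda|\le A$ and $\Re\lambda\ge C_A$.

Let $\chi_0$ be supported in the interior of $X_1$ and equal to $1$ near $X\setminus\{\tau>\tau_0\}$. Then
\begin{equation}\label{eq:glue}
(1-\chi_0)G=R_0\big((1-\chi_0)(I+EqG)-[\Delta_g,\chi_0]G\big).
\end{equation}
Fix $\chi_1\in C_c^\infty$ equal to $1$ near $\supp\chi$, and put $\bG=\chi_1G\chi_1$. If $|q|\le C\chi$, then \eqref{eq:glue} and its transpose give, in the same region,
\begin{equation}\label{eq:cut}
\|\bG(\lambda)\|\le C_A|\lambda|^C(1+\|\chi G(\lambda)\chi\|).
\end{equation}

Next insert \eqref{eq:glue} and its transpose into the identity $G(\lambda)-G(\lambda')=(\lambda^2-\lambda'^2)G(\lambda')(1+q)G(\lambda)$. We obtain
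\begin{equation}\label{eq:resid}
\frac{\bG(\lambda)-\bG(\lambda')}{\lambda-\lambda'}=\bG(\lambda')B_0\bG(\lambda)+\bG(\lambda')B_1+B_2\bG(\lambda)+B_3 .
\end{equation}
The $B_k(\lambda,\lambda')$ are built from cutoffs of $R_0(\lambda)$, $R_0(\lambda')$ and $R_0(\lambda')R_0(\lambda)=(R_0(\lambda)-R_0(\lambda'))/(\lambda^2-\lambda'^2)$. So they are holomorphic and $\Oo_A(|\lambda|^C)$ on $L^2$ when $\lambda,\lambda'$ lie in that region and have comparable real parts.

\section{Averaging over the metric}\label{av}

Fix $T$, and let $q_0$ be admissible with $\|q_0\|_{C^{10}}\le\eps_1/2$. Put $n=\lfloor(\log L)^2\rfloor$, $j=C_1n$ and $\rho=2^{-j}=h^{o(1)}$, where the integer $C_1$ is large. Define
\[
q_\xi=q_0+h^{1/2}\sum_i\xi_if_{j,i},
\]
where the $\xi_i$ are independent with a common density in $C_c^\infty((-1,1))$. If $q_0$ is the series \eqref{eq:q}, or a partial sum including level $j$, the coefficients of $q_0$ and of $q_\xi$ have laws at total variation distance at most
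\begin{equation}\label{eq:tv}
C\eps_0^{-1}h^{1/2}2^{j(K_j+2)}\le C\eps_0^{-1}h^{1/4}.
\end{equation}
Here we used that $K_j\le K_1+1+\log_2j$. Thus statements which hold with high probability in $\xi$, uniformly in $q_0$, pass to the series.

Call two pairs of words \emph{similar} if each pair has at most $n^3$ distinct subwords of $n$ letters which occur neither in the words of the other pair nor in their inverses.

\begin{lem}\label{l:count}
Among pairs of words with $\ell\le TL$, each is similar to at most $h^{-o(1)}$ others.
\end{lem}

\begin{proof}
There are at most $e^{Cn^4}$ choices for the exceptional subwords. Cut the unknown words into pieces of $n$ letters and two remainders. Each piece comes from a list of size $\Oo(L)$. The total is at most $e^{Cn^4}(CL)^{CL/n}=e^{o(L)}$.
\end{proof}

\begin{lem}\label{l:dec}
For $1\le k\le4$, let $\ell(\gamma_k)\le TL$, let $x_k,y_k$ be at bounded distance from $o$, and let $h\lambda_k\in[\frac12,3]$. Let $d_k(\xi)$ be the length of $c_k=[y_k,\gamma_kx_k]$ for the metric given by $q_\xi+h\theta_kf$, where $f$ is a fixed smooth function and $\theta_k=\Oo(1)$. Suppose that
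\[
y_1=y_2,\quad\lambda_1=\lambda_2,\quad\gamma_1=p\cdot\gamma_1',\quad\gamma_2=p\cdot\gamma_2',
\]
and that $(\gamma_1',\gamma_3)$ is not similar to $(\gamma_2',\gamma_4)$. If $\partial_{\xi_i}^kb=\Oo_k(h^{-C})$ for all $i,k$, then
\[
\EE\Big(b(\xi)\,e^{i(\lambda_1d_1-\lambda_2d_2+\lambda_3d_3-\lambda_4d_4)}\Big)=\Oo(h^\infty).
\]
The same holds with $c_3,c_4$ omitted and $\gamma_3,\gamma_4$ empty.
\end{lem}

\begin{proof}
As $\xi$ and $\theta_k$ vary, the segments move by $\Oo(h^{1/3})\ll\rho^3$, so we may argue with the segments of $q_0$. If $C_2$ is large, $c_1$ and $c_2$ are $\rho^3$-close up to time $\max(0,\ell(p)-C_2n)$. Let $c_1',c_2'$ be what remains after that time.

By symmetry we may assume that $(\gamma_1',\gamma_3)$ has more than $n^3$ exceptional subwords. Choose an occurrence of each, and discard the $\Oo(n)$ occurrences within $Cn$ letters of an end. To each remaining subword $w$ attach, by (G1), a unit piece $c_w$ of $c_1'$ or $c_3$ near its middle. These pieces project into $X_1$. We claim that one of them contains a point whose projection is at distance more than $3\rho$ from the projection of $c_2'\cup c_4$.

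Suppose not. Only $\Oo(L)$ translates of $c_2'$ and $c_4$ come near $c_w$. So one of them is within $3\rho$ of $c_w$ on a set of length at least $c/L$. The two geodesics are then $CL\rho$-close in phase space, up to orientation. They stay within distance $1$ for time $C_3n$ in both directions, where $C_3$ is as large as we like if $C_1$ is large.

If this happens further than $Cn$ from the ends of $c_2'$ or $c_4$, then by (G1) the two paths in the Cayley tree share the edges of $w$. This is impossible, since $w$ is exceptional. Otherwise it happens on one of $\Oo(n)$ unit pieces near those ends. The geodesics attached to one such piece travel together, so their words $w$ are, up to inversion, subwords of a single word of $\Oo(n)$ letters. This accounts for only $\Oo(n^2)$ words, which proves the claim.

Choose $i$ with $f_{j,i}\ge c$ at the point found. We have
\[
\partial_{\xi_i}d_k=\tfrac12h^{1/2}\int_{c_k}\frac{f_{j,i}}{1+q_\xi+h\theta_kf}.
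\]
The integrals over the initial parts of $c_1,c_2$ cancel up to $\Oo(L\rho^2)$. Those over $c_2',c_4$ vanish. Those over $c_1',c_3$ are nonnegative with sum at least $c\rho$. So the $\xi_i$-derivative of the phase is at least $c\rho h^{-1/2}$. Its higher $\xi_i$-derivatives are $\Oo(h^{-1/5})$ by Lemma \ref{l:had}, and we integrate by parts in $\xi_i$.
\end{proof}

\section{Upper bounds on the number of resonances}\label{up}

In this section we put $m(\alpha)=-1$ for $\alpha<\gc/2$.

\begin{prop}\label{p:split}
Almost surely, for every $\alpha>0$ and $m'>m(\alpha)$ there are $\alpha'>\alpha$ and $C$ with the following property. For every $N$ and all large integers $R$, there are an orthogonal projector $\Pi$ of rank at most $R^{m'}$ and a holomorphic family $G^\flat(\lambda)=\Oo(R^{C_N})$ on
\[
|\Re\lambda-R|\le\log R,\qquad-\alpha'\le\Im\lambda\le\beta,
\]
such that
\[
(I-\Pi)(\bG-G^\flat)\big|_{\Im\lambda=\beta}=\Oo(R^{-N}),\qquad\int_{\Im\lambda=-\alpha'}\|G^\flat(\lambda)\|\,|d\lambda|\le R^C .
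\]
\end{prop}

\begin{proof}
Let $h=2^{-k}$ and $1/h\le R\le2/h$. Choose a rational $m\in(m(\alpha),m')$, a small $\kappa$, and a large $T$ depending on $N$. All the functions \eqref{eq:q} are admissible for suitable $C_k$.

\emph{Blocks.} A \emph{block} is a word $w$ with $J(w)\ge1/h$ whose proper prefixes have $J<1/h$. Then $J(w)\le C/h$ and $\ell(w)$ is comparable to $L$. Let $\cW_s$ be the set of blocks with $\lfloor\ell(w)\rfloor=s$. Call its elements \emph{rare} if $\#\cW_s\le h^{-m}$. There are $\Oo(Lh^{-m})$ rare blocks, and none if $m<0$.

Every word is uniquely a product of blocks followed by a remainder with no block as a prefix. Call a word \emph{common} if none of its blocks, except possibly the last, is rare. Define
\[
G^\flat(\lambda;x,y)=\chi_1(x)\chi_1(y)\sum_{\gamma\text{ common},\ \ell(\gamma)\le TL}G^H(\lambda;\gamma x,y).
\]

\emph{The mean square.} Define blocks using $q_0$, and $G^H$ using $q_\xi$. Expand $\|G^\flat\|_2^2$ as a sum over pairs of words, and apply Lemma \ref{l:dec} with $p$ empty. For similar words use $2|ab|\le|a|^2+|b|^2$ and Lemma \ref{l:count}. For fixed $\alpha'$ this gives
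\begin{equation}\label{eq:ms}
\EE\int_{1/(2h)}^{3/h}\|G^\flat(\lambda-i\alpha')\|_2^2\,d\lambda\le h^{-2}\Big(1+\sum_{\gamma\text{ common},\ \ell(\gamma)\le TL}\frac{e^{2\alpha'\ell(\gamma)}}{J(\gamma)}\Big).
\end{equation}
We apply Markov's inequality, \eqref{eq:tv} and the Borel--Cantelli lemma. Almost surely, for all rational values of the parameters and all small dyadic $h$, \eqref{eq:ms} holds for $q$ without the expectation and with $h^{-3}$ in place of $h^{-2}$. The blocks are then defined by some $q_0$ within $h^{1/4}$ of $q$ in $C^{10}$. Fix such a $q$.

There is a rational $\alpha'>\alpha$ such that, for small $h$,
\begin{equation}\label{eq:heavy}
\#\cW_s>h^{-m}\ \Longrightarrow\ h\,\#\cW_s\le e^{-2\alpha's}.
\end{equation}
Otherwise take a sequence of counterexamples with $h\to0$ and $\alpha'\to\alpha$, and average arc length over the segments $[o,wo]$, $w\in\cW_s$. As in the proof of the variational principle, a subsequence converges to an invariant measure with $\Lambda=\lim L/s$ and $H\ge\lim s^{-1}\log\#\cW_s$. Then $H\ge m\Lambda$ and $\Lambda-H\le2\alpha$. This contradicts $m>m(\alpha)$ if $\alpha\ge\gc/2$, and the definition of $\gc$ if $\alpha<\gc/2$.

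A word in \eqref{eq:ms} has $\Oo(T)$ blocks. Its last block and remainder have total length at most $CL$. By \eqref{eq:heavy} and (G2), the sum is at most $h^{-C}(CL)^{CT}$, with $C$ independent of $T$. This proves the integral bound.

\emph{The other words.} On $\Im\lambda=\beta$, words with $\ell\ge TL-C$ contribute $\Oo(R^{-N})$ to $\bG$. A word which is not common is $\gamma_1\cdot w\cdot\gamma_2$, where $w$ is its first rare block and $\gamma_2$ begins with a block. We may restrict to $\ell(\gamma_1),\ell(\gamma_2)\le TL$. The set of possible $\gamma_2$ then depends only on $w$.

Put $x'=\gamma_2x$ and $y'=(\gamma_1w)^{-1}y$. Let $\psi(z)=\psi_0(d(z,y')-d(o,y'))$, where $\psi_0$ is smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Since $\psi=1$ near $y'$ and $\psi=0$ near $x'$,
\[
\tG(x',y')=-\int\tG(x',z)\,[\Delta_g,\psi]\tG(z,y')\,dz .
\]
If the gradient of $d(x',z)+d(z,y')$ is small, then $z$ is at bounded distance from $[x',y']$. On $\supp d\psi$ it is then at bounded distance from $o$. By Lemma \ref{l:had} and nonstationary phase, we may insert a fixed cutoff $\psi_1(z)$ to a large ball about $o$, with negligible error.

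On that ball the gradient of $d(z,y')-d(z,w^{-1}o)$ is $\Oo(h)$, by (G3). By interpolation with Lemma \ref{l:had}, its derivatives of order $k\ge 1$ are $\Oo(h^{1-20\kappa k})$. Hence, up to a negligible error,
\[
\psi_1[\Delta_g,\psi]\tG(\cdot,y')=e^{iRd(\cdot,w^{-1}o)}v,\qquad\partial^kv=\Oo(h^{-1-20\kappa k}).
\]
Truncate the Fourier series of $v$ at frequency $h^{-30\kappa}$. The left hand side is then negligibly close to a space $V_w$ of dimension $\Oo(h^{-60\kappa})$, independent of $\gamma_1$, $y$ and $\lambda$.

So the sum over $\gamma_1,\gamma_2$ is negligibly close to an operator with range in the image of $V_w$ under
\[
v\longmapsto\chi_1(x)\sum_{\gamma_2}\int\tG(\lambda;\gamma_2x,z)v(z)\,dz .
\]
This map is holomorphic and polynomially bounded for $\Im\lambda>\beta-1$. Taylor polynomials of degree $\Oo(L)$ at $\Oo(L)$ points remove the dependence of the image on $\lambda$. We let $\Pi$ project onto the sum of the resulting spaces over all rare $w$. Its rank is $\Oo(L^3h^{-m-60\kappa})$.
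\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}, parts (i) and (ii)]
By symmetry we consider $\Re\lambda>0$. Take $\alpha<\alpha''<\alpha'$, put $t=T_1\log R$, and let $\lambda$ lie in the rectangle $|\Re\lambda-R|<3$, $-\alpha''<\Im\lambda<\frac52$. Multiply \eqref{eq:resid} by
\[
(2\pi i)^{-1}e^{2(\lambda-R)^2-2(\lambda'-R)^2}e^{-i(\lambda'-\lambda)t}
\]
and integrate over $\lambda'\in R+[-\log R,\log R]+i\beta$. In the terms without $\bG(\lambda')$, move the contour to $\Im\lambda'=-\alpha'$. The vertical sides are negligible, and the pole at $\lambda'=\lambda$ gives $\bG(\lambda)$. Thus
\[
(I-M(\lambda)-M'(\lambda))\bG(\lambda)\ \text{ is holomorphic},\qquad M'=\Oo(R^Ce^{-(\alpha'-\alpha'')t}),
\]
where $M$ is the integral of $\bG(\lambda')B_0$, and $M,M'$ are holomorphic.

In $(I-\Pi)M$ replace $\bG$ by $G^\flat$ and move the contour in the same way. Choosing $T_1$ large and then $N$ large, we get $\|M''\|\le\frac14$ for $M''=(I-\Pi)M+M'$. Let
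\[
D(\lambda)=\det\big(I-(I-M'')^{-1}\Pi M\big).
\]
By unique continuation, the residue of $\bG$ at a resonance has rank $m_R$. By the Gohberg--Sigal factorization \cite[Appendix C]{DZ}, this rank is at most the order of vanishing of $D$.

We have $\log|D|\le CR^{m'}\log R$. At $\lambda=R+2i$, moving the contour in $M$ to $\Im\lambda'=1$ gives $M=\Oo(R^Ce^{-t})$, so $\log|D(R+2i)|\ge-CR^{m'}$. Jensen's formula now gives (ii). For (i) take $m'<0$, so that $\Pi=0$ and $D=1$.
\end{proof}

\section{Resolvent bounds and finite rank approximation}\label{re}

From now on $r$ is large, and
\[
j_1=\lfloor\tfrac1{200}\log_2r\rfloor,\qquad K=K_{j_1},\qquad t=K^{3/2}\log r .
\]
Until the last paragraph of \S\ref{lo} we regard $K$ as a large fixed number and let $r\to\infty$. The estimates will be uniform over all sequences \eqref{eq:K} with $K_{j_1}=K$. In this section, exponents denoted by $C$ do not depend on $K$.

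\subsection{A resolvent bound}
Let $G^\sharp=G-(\Delta_g+1)^{-1}$, which has a continuous kernel, and put $S(\lambda)=\sup_{x,y}\chi(x)\chi(y)|G^\sharp(\lambda;x,y)|$.

\begin{prop}\label{p:res}
Fix $A$, and let $\Omega=\{r^{1/3}\le\Re\lambda\le r,\ |\Im\lambda|\le A\}$. There are at most $r^C$ resonances in $\Omega$. With probability at least $1-C/(\eps_0r)$,
\begin{equation}\label{eq:res}
\int_\Omega S(\lambda)^{2/3}\,d\Re\lambda\,d\Im\lambda\le r^{CK}.
\end{equation}
\end{prop}

\begin{proof}
Fix $q$, a function $f$ with $|f|\le2\chi$, and $\lambda_0=R+iB$, where $r^{1/3}\le R\le r$ and $B$ is a large constant. Choose cutoffs so that each of $\chi,\chi',\chi_1,\chi_2,\chi_3$ equals $1$ near the support of the preceding one. Put
\begin{gather*}
Q(\lambda)=\chi_2G_q(\lambda_0)\chi_1+(1-\chi')R_0(\lambda)(1-\chi_1),\\
(\Delta_g-E(1+q+\zeta f))Q(\lambda)=I+U(\lambda,\zeta).
\end{gather*}
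Explicitly,
\[
\begin{split}
U={}&[\Delta_g,\chi_2]G_q(\lambda_0)\chi_1-[\Delta_g,\chi']R_0(\lambda)(1-\chi_1)\\
&+\big((\lambda_0^2-\lambda^2)(1+q)-E\zeta f\big)\chi_2G_q(\lambda_0)\chi_1 .
\end{split}
\]
By elliptic regularity, $\|U\chi_3\|_2\le r^C$ for bounded $\lambda-\lambda_0$ and $\zeta$. By the spectral theorem, $\|U(\lambda_0,0)\|\le C/B\le\frac12$. So $F=\det_2(I+U\chi_3)$ is holomorphic and satisfies
\[
\log|F|\le r^C,\qquad\log|F(\lambda_0,0)|\ge-r^C.
\]
Since $G\chi_3=Q\chi_3(I+U\chi_3)^{-1}$, Jensen's formula gives the first statement.

The operator $U$ is affine in $\zeta$, with $\partial_\zeta U=-EfQ$, and $G$ is symmetric. Therefore
\begin{equation}\label{eq:second}
\partial_\zeta^2\log F=-E^2\iint f(x)f(y)\,G_{q+\zeta f}(x,y)^2\,dx\,dy .
\end{equation}
For fixed $\lambda$ put $n(\lambda)=2r^C-\log|F(\lambda,0)|$. On $|\zeta|\le1$, the left hand side of \eqref{eq:second} is $-\sum(\zeta-\zeta_l)^{-2}+\Oo(n(\lambda))$, where the sum is over the $\Oo(n(\lambda))$ zeros in $|\zeta|\le2$. Hence
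\[
\int_{-1}^1|\partial^2_\zeta\log F|^{1/3}d\zeta\le Cn(\lambda).
\]
By subharmonicity, the integral of $n$ over a bounded disc about $\lambda_0$ is at most $r^C$. Apply this to $f=f_{j,i}$ and $f=f_{j,i}+f_{j,i'}$, integrate over the remaining coefficients, and polarize. We obtain
\begin{equation}\label{eq:pol}
\EE\int_\Omega\Big|\iint f_{j,i}(x)f_{j,i'}(y)G(x,y)^2\,dx\,dy\Big|^{1/3}\le\eps_0^{-1}r^C2^{jK_j}.
\end{equation}

In each variable, $(\Delta_g+1)G^\sharp=(1+E(1+q))G$. Elliptic estimates and \eqref{eq:cut} give $\|G(\cdot,y)\|_{L^2}\le r^C(1+S)$ near $\supp\chi$. They then give the same bound for $G^\sharp(\cdot,y)$, first in $H^2$ and next in $W^{2,4}$. So on $\supp\chi\times\supp\chi$, the supremum and the Lipschitz constant of $G^\sharp$ are at most $r^{C_1}(1+S)$.

Suppose that $S\ge r$, and that it is attained at $(x_0,y_0)$. Then $\chi(x_0),\chi(y_0)\ge r^{-C_1}/2$. Take $2^j$ comparable to $r^{C_1+1}$, and $i,i'$ with $\chi_{j,i}(x_0),\chi_{j,i'}(y_0)\ge c$. On the support of $f_{j,i}\otimes f_{j,i'}$ we have $G^\sharp=(1+o(1))G^\sharp(x_0,y_0)$. The kernel of $(\Delta_g+1)^{-1}$ has root mean square $\Oo(\log r)$ for this weight. So the double integral in \eqref{eq:pol} has modulus at least $r^{-C}S^2$.

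Sum \eqref{eq:pol} over $i,i'$. Since $K_j\le K+C$ by \eqref{eq:K}, the expectation of the left hand side of \eqref{eq:res} is at most $\eps_0^{-1}r^{CK}$. Markov's inequality completes the proof.
\end{proof}

\subsection{The propagator}
For $r^{1/2}\le\lambda\le r/2$ define an operator on $L^2(\cI)$ by
\[
W_q(\lambda)=\int_{[-\log r,\log r]+i\beta}e^{-z^2-izt}\,G_q(\lambda+z)|_{\cI\times\cI}\,dz .
\]
This is the wave propagator near time $t$, localized near frequency $\lambda$. At time $t$ the small scales of $q$ cannot be treated by geometric optics, so we remove them by interpolation. Let $q'$ be the part of \eqref{eq:q} with $j\le j_1$. It is admissible for $r^{1/2}\le1/h\le r$, with $\kappa=1/100$ and constants independent of $(K_j)$.

\begin{prop}\label{p:rank}
Fix $\alpha$, and let $K$ and then $r$ be large. Let $\cB$ be an event on which $N(\alpha,r)\le N_0$ and \eqref{eq:res} holds with $A=\alpha+\beta+1$. If $\PP(\cB\mid q')\ge1/r$, then there is a function $k(\lambda)$ with $\int k\,d\lambda\le t^2N_0$ such that $W_{q'}(\lambda)$ is within $r^{CK}e^{-\alpha t}$, in Hilbert--Schmidt norm, of an operator of rank at most $k(\lambda)$.
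\end{prop}

\begin{proof}
Let $q\in\cB$. The function $S^{2/3}$ is subharmonic away from the poles. So $S\le r^{CK}$ at distance at least $r^{-C}$ from the poles and from $\partial\Omega$. Move the contour defining $W_q$ down to a line $\Im z\in[-\alpha,-\alpha+1/t]$, choosing this line and the sides to stay that far from the poles. The sides contribute $\Oo(r^{-\infty})$. Thus $W_q(\lambda)$ is within $r^{CK}e^{-\alpha t}$ of a sum of residues. The rank of this sum is at most the number of resonances $\lambda_l$ with $\Im\lambda_l\ge-\alpha$ and $|\Re\lambda_l-\lambda|\le\log r$.

By the Neumann series on $\Im z=\beta$, the operator $W_{q'+u}$ is holomorphic in $u\in L^\infty(\supp\chi)$ for $\|u\|_\infty\le r^{-3}$. Its Hilbert--Schmidt norm there is at most $e^{(\beta+1)t}$. Write $q=q'+q''+q'''$, where $q'''$ contains the levels $j>C_2K^{1/2}\log r$. We have $\|q''\|_\infty\le r^{-cK}$. If $C_2$ is large, depending on $\alpha$ and $\beta$, then up to $\Oo(e^{-(\alpha+1)t})$ the operator $W_{q'+\zeta q''+q'''}$ is independent of $q'''$ and is a polynomial in $\zeta\in[0,1]$ of degree $D\le CK^{1/2}$.

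The term $q''$ has $n_1\le r^{CK^{1/2}}$ coefficients. By Fubini's theorem and polar coordinates in their cube, there are $q'',q'''$ such that $q'+\zeta q''+q'''\in\cB$ for a set of $\zeta\in[0,1]$ of measure at least $1/(n_1r)$. Choose $D+1$ points of this set, separated by $1/(4n_1rD)$. Lagrange interpolation at $\zeta=0$ has coefficients at most $(4n_1rD)^D\le r^{CK}$, which is $o(e^t)$ when $K$ is large. So $W_{q'}$ is a combination of $D+1$ of the operators considered above, up to an acceptable error.
\end{proof}

\section{Construction of weights}\label{we}

A \emph{datum} consists of a finite rational combination $f$ of the $f_{j,i}$ and positive rationals $\alpha,\delta,\eps,C_*$ with $10\eps<\delta<1$. Put
\[
F(\gamma)=\int_{[o,\gamma o]}\frac f{1+q},\qquad\Psi=F-\log J,
\]
and let $\cP$ and $Z$ be as in (G4). Let $\cQ$ be the set of $q$ for which $\cP\ge10\eps-2\alpha$ and, for all $\gamma$ and $s\ge0$,
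\begin{equation}\label{eq:Q}
\begin{gathered}
F(\gamma)\le\eps\ell(\gamma)+C_*,\qquad
\Psi(\gamma)\le\cP\ell(\gamma)-\delta\log J(\gamma)+C_*,\\
C_*^{-1}\le e^{-\cP s}Z(s)\le C_* .
\end{gathered}
\end{equation}
We say that $q$ is \emph{close to} $\cQ$ if it is within $\Oo(h^{1/4})$ of $\cQ$ in $C^{10}$. By (G2), \eqref{eq:Q} then holds for lengths $\Oo(L)$ with a larger constant, where $\cP$ is the pressure of the nearby element of $\cQ$.

\begin{lem}\label{l:data}
Let $q$ be smooth, and let $\nu$ be ergodic with $\Lambda(\nu)-H(\nu)<2\alpha$ and $0<\delta<H(\nu)/\Lambda(\nu)$. Then for every small $\eps$ there are $f$ and $C_*$ such that $q\in\cQ$.
\end{lem}

\begin{proof}
Put $\delta_0=H(\nu)/\Lambda(\nu)$. For $v\in\cK$ let $\varphi_T(v)$ be $T^{-1}\log Y$ for the segment of length $T$ centred at $v$. Define
\[
\Phi=(1-\delta_0)\min(0,\varphi_T-\Lambda(\nu)).
\]
This is a continuous even function. For large $T$, the ergodic theorem gives $\int\Phi\,d\nu\ge-\eps/4$, and $|\int\varphi_T\,d\nu'-\Lambda(\nu')|\le\eps/4$ for all invariant $\nu'$. By Lemma \ref{l:base} we can choose $f$ so that the integrals of $u=f/(1+q)$ and of $\Phi$ against any $\nu'$ differ by at most $\eps/4$.

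Then $\cP\ge H(\nu)-\Lambda(\nu)-\eps/2$. For all $\nu'$ we have $\int u\,d\nu'<\eps$ and
\[
\int u\,d\nu'-\Lambda(\nu')\le H(\nu)-\Lambda(\nu)-\delta_0\Lambda(\nu')+\eps/2<\cP-\delta\Lambda(\nu'),
\]
if $\eps$ is small. A sequence of words violating one of the first two bounds in \eqref{eq:Q} with $C_*\to\infty$ would produce an invariant measure violating these strict inequalities. The last bound is (G4).
\end{proof}

The second bound in \eqref{eq:Q} prevents differences of lengths from concentrating. To see this we need a geometric lemma.

\begin{lem}\label{l:quad}
Let $z,z',x,x'\in\partial\tX_1$. Suppose that a shortest segment $\sigma$ between $[z,z']$ and $[x,x']$ has length at least $c_1>0$. Then
\[
|d(z,x)+d(z',x')-d(z,x')-d(z',x)|\ge c\,\frac{\min(1,d(z,z'))\min(1,d(x,x'))}{Y(\sigma)} .
\]
\end{lem}

\begin{proof}
Integrate the mixed derivative of $d$ over $[z,z']\times[x,x']$. It equals $\pm Y^{-1}\sin\phi\sin\phi'$, where $\phi,\phi'$ are the angles between the connecting geodesic and the two chords. By strict convexity, each chord lies on one side of the complete geodesic containing the other. So the sign is constant.

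At an interior point of a chord, $\sigma$ makes a right angle with it. At an endpoint the angle is at least $\pi/2$. It is also at most $\pi-c$, because a segment of length at least $c_1$ in $\tX_1$ meets the boundary uniformly transversally. Hence the integrand has modulus at least $c/Y(\sigma)$ within a fixed distance of the two ends of $\sigma$.
\end{proof}

Let $\Gamma_t=\{\gamma:|\ell(\gamma)-t|\le2t^{2/3}\}$, and let $r^{1/2}\le1/h\le r$. Note that $e^{Ct^{2/3}}=h^{-o(1)}$.

\begin{lem}\label{l:nonc}
Let $q$ be close to $\cQ$. Let $\gamma_1,\gamma_2$ have no common initial letter, let $x,x'\in\cI$, and put $b=\min(1,d(\gamma_1x,\gamma_2x'))$. Then for all $a\in\RR$ and $\eta>0$,
\[
\begin{split}
&\sum_pe^{\Psi(p\cdot\gamma_1)}\,\big|\{y\in\cI:|d(y,p\gamma_1x)-d(y,p\gamma_2x')-a|\le\eta\}\big|\\
&\qquad\le h^{-o(1)}(\eta/b)^\delta\,e^{\cP t}\,e^{\Psi(\gamma_1)-\cP\ell(\gamma_1)},
\end{split}
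\]
where the sum is over $p$ with $p\cdot\gamma_1,\,p\cdot\gamma_2\in\Gamma_t$.
\end{lem}

\begin{proof}
Put $z=p^{-1}y$. The condition says that $d(z,\gamma_1x)-d(z,\gamma_2x')$ lies in a given interval of length $2\eta$. Divide the $p$ into boundedly many classes according to the first $n_0$ letters of $p^{-1}$, where $n_0$ is large. A shorter word forms a class by itself.

Let $z,z'$ come from the same class, and let $w$ be the longest common prefix of their words. By (G1), a shortest segment from $[z,z']$ to $[\gamma_1x,\gamma_2x']$ has ends within $\Oo(1)$ of $wo$ and $o$. So it has $Y\le CJ(w)$. Its length is bounded below. For long words this follows from the choice of $n_0$. For a short word it holds because $\cI$ is short, while the part of $[\gamma_1x,\gamma_2x']$ near $z$ is far from both ends of that chord, hence away from $\partial\tX_1$.

Suppose that several words of a class contribute, and let $w$ be the longest prefix common to all of their inverses. Distinct translates of $\cI$ are separated, so Lemma \ref{l:quad} gives $J(w)\ge cb/\eta$. By (G2) and \eqref{eq:Q}, the sum of $e^{\Psi(p)}$ over these words is at most
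\[
h^{-o(1)}e^{\cP(t-\ell(\gamma_1))}e^{\Psi(w)-\cP\ell(w)}\le h^{-o(1)}e^{\cP(t-\ell(\gamma_1))}J(w)^{-\delta}.
\]
If a single $p$ contributes, Lemma \ref{l:quad} confines $y$ to a set of measure at most $C\min(1,\eta J(p)/b)\le C(\eta J(p)/b)^\delta$. We then use $e^{\Psi(p)}\le Ce^{\cP\ell(p)}J(p)^{-\delta}$.
\end{proof}

\section{Lower bounds on the number of resonances}\label{lo}

Fix a datum, and let $r^{1-\eps}\le1/h\le r/4$. We take $K$ so large that the factor $r^{CK}$ in Proposition \ref{p:rank}, and also $1/h$, are at most $e^{\eps t/2}$. Constants may now depend on the datum and on $K$. Fix $0\le\varphi\in C_c^\infty((1,2))$ of integral $1$, and write $\langle u\rangle=h\int u(\lambda)\varphi(h\lambda)\,d\lambda$.

\subsection{An average of large rank}
Let $q$ be admissible. Insert Lemma \ref{l:had} into the definition of $W_q$. Terms with $d>TL$ are negligible for large $T$. If $d\le TL$ and $|d-t|\ge t^{2/3}$, moving the contour to $\Im z=\pm t^{1/2}$ gives $\Oo(h^\infty)$. For the remaining terms we move it to the real axis. Up to a negligible error in $L^2(\cI\times\cI)$,
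\begin{equation}\label{eq:W}
\begin{gathered}
W_q(\lambda;x,y)=\sum_{\gamma\in\Gamma_t}e^{i\lambda d}b_\gamma,\qquad d=d(y,\gamma x),\\
b_\gamma=c_0'\lambda^{-1/2}Y^{-1/2}\big(e^{-(d-t)^2/4}+\Oo(h^{1/2})\big).
\end{gathered}
\end{equation}
The derivatives $(\lambda\partial_\lambda)^kb_\gamma$ are $\Oo(h^{1/2}Y^{-1/2})$. A derivative in a parameter $\zeta$ as in Lemma \ref{l:had} costs $h^{-1/10}$.

Replace $q$ by $q+h\theta f$, with $\theta$ bounded, and let $u=\int_{[y,\gamma x]}f/(1+q)$. The first variation of length and Taylor's formula turn the term of $\gamma$ into
\begin{equation}\label{eq:theta}
e^{i\lambda d}e^{i\lambda h\theta u/2}\sum_{k<k_0}\theta^kb_{\gamma,k},\qquad b_{\gamma,0}=b_\gamma,\quad b_{\gamma,k}=\Oo(h^{1/2+k/3}Y^{-1/2}),
\end{equation}
up to a negligible error. Since $u=\Oo(t)$, we see in particular that
\begin{equation}\label{eq:poly}
\theta\mapsto W_{q+h\theta f}(\lambda)\ \text{ is negligibly close to a polynomial of degree }\Oo(t).
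\end{equation}

Let $\theta_0$ be a large constant. We call $q$ \emph{$h$-regular} if there are $V\ge he^{(10\eps-2\alpha)t}$ and functions $\phi_\lambda$ with $\int|\phi_\lambda|\,d\theta\le Ce^{\eps t}$ such that the operator
\[
A(\lambda)=\int_{-\theta_0}^{\theta_0}W_{q+h\theta f}(\lambda)\,\phi_\lambda(\theta)\,d\theta
\]
satisfies
\begin{equation}\label{eq:reg}
\langle\|A\|_2^2\rangle\ge V/t^2,\qquad\langle\|A\|_4^4\rangle\le h^{\delta-3\eps}V^2 .
\end{equation}

\begin{prop}\label{p:reg}
Let $q_0$ be as in \S\ref{av} and close to $\cQ$. Then for small $h$, uniformly in $q_0$, the function $q_\xi$ is $h$-regular with probability at least $1-h^{\eps/2}$.
\end{prop}

\begin{proof}
Put $V=he^{\cP t}$. By \eqref{eq:Q} and the pigeonhole principle, there is $u_0\le\eps t+C$ such that the words with $|F(\gamma)-u_0|\le1$ carry a proportion $c/t$ of $Z(t)$. Define $\phi_\lambda$ by
\[
\int_\RR\phi_\lambda(\theta)e^{i\lambda h\theta u/2}d\theta=w(u):=\exp\Big(\frac u2-\frac{(u-u_0)^2}{\eps t}\Big).
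\]
This is a modulated Gaussian. Its $L^1$ norm is $\max w\le Ce^{\eps t}$, and its part outside $[-\theta_0,\theta_0]$ is negligible for large $\theta_0$. For $u=\Oo(t)$ we have $w^{(k)}=\Oo(w)$. So \eqref{eq:theta} shows that, up to negligible errors, the kernel of $A$ is $\sum_{\gamma\in\Gamma_t}e^{i\lambda d}a_\gamma$, where
\[
a_\gamma=c_0'\lambda^{-1/2}Y^{-1/2}w(u)\big(e^{-(d-t)^2/4}+\Oo(h^{1/3})\big).
\]
In particular $|a_\gamma|^2\le Che^{\Psi(\gamma)}$. The integral formula for $a_\gamma$ also gives the crude bound $(\lambda\partial_\lambda)^ka_\gamma=\Oo(t^ke^{Ct})$.

\emph{The fourth moment.} The quantity $\langle\|A\|_4^4\rangle$ is a sum over four words of integrals, in $\lambda$ and in $x,x',y,y'\in\cI$, of
\[
a_1\bar a_2a_3\bar a_4\,e^{i\lambda(d_1-d_2+d_3-d_4)}.
\]
Here the indices refer to the segments $[y,\gamma_1x]$, $[y,\gamma_2x']$, $[y',\gamma_3x']$ and $[y',\gamma_4x]$. Write $\gamma_k=p\cdot\gamma_k'$ for $k=1,2$, with $p$ maximal. If $(\gamma_1',\gamma_3)$ and $(\gamma_2',\gamma_4)$ are not similar, the expectation is negligible, by Lemma \ref{l:dec} applied under the $\theta$-integrals.

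For similar pairs we fix $\xi$ and integrate by parts in $\lambda$. Up to a negligible error, this restricts us to
\[
|d_1-d_2+d_3-d_4|\le h^{1-\eps}.
\]
We have
\[
|a_1a_2a_3a_4|\le Ch^2\big(e^{\Psi(\gamma_1)+\Psi(\gamma_3)}+e^{\Psi(\gamma_2)+\Psi(\gamma_4)}\big),
\]
and by symmetry it suffices to treat the first term. Neither $d_3-d_4$ nor the similarity condition involves $p$ or $y$. So we may sum over $p$ and integrate over $y$ using Lemma \ref{l:nonc}. There $b\ge c|x-x'|$, and $|x-x'|^{-\delta}$ is integrable. Lemma \ref{l:count} bounds the number of pairs $(\gamma_2',\gamma_4)$. By \eqref{eq:Q}, the remaining sums over $\gamma_1'$ and $\gamma_3$ are $\Oo(t)$ and $h^{-o(1)}e^{\cP t}$. Hence
\[
\EE\langle\|A\|_4^4\rangle\le h^{\delta-2\eps}V^2 .
\]

\emph{The second moment.} By the choice of $u_0$, the diagonal terms of $\langle\|A\|_2^2\rangle$ sum to at least $cV/t$ for every $\xi$. Let $O$ be the sum of the other terms. Then $\EE|O|^2$ is again a sum over four words. Now $\gamma_1\ne\gamma_2$, the first two segments have the same $x,y$, the last two have the same $x',y'$, and the phase is $\lambda(d_1-d_2)+\lambda'(d_3-d_4)$.

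Lemma \ref{l:dec} applies as before, and integration in $\lambda$ restricts us to $|d_1-d_2|\le h^{1-\eps}$. Lemma \ref{l:nonc} applies with $a=0$ and $b\ge c$. So $\EE|O|^2\le h^{\delta-2\eps}V^2$ as well. Markov's inequality gives both bounds in \eqref{eq:reg}.
\end{proof}

\subsection{Porosity of the exceptional set}
Let $\cB$ be the event that
\[
q\in\cQ,\qquad N(\alpha,r)\le r^{1+\delta-10\eps},\qquad\text{and \eqref{eq:res} holds},
\]
and let $\cB'=\{q':\PP(\cB\mid q')\ge1/r\}$. Every element of $\cB'$ is close to $\cQ$, since $\|q-q'\|_{C^{10}}\le1/r$ for large $K$.

\begin{lem}\label{l:por}
There is $\eta>0$ with the following property for large $r$. Divide $[-\theta_0,\theta_0]$ into $\lfloor t^3\rfloor$ equal intervals. If $q'\in\cB'$ is $h$-regular, then a proportion at least $\eta$ of these intervals contain no $\theta$ with $q'+h\theta f\in\cB'$.
\end{lem}

\begin{proof}
Suppose not. Choose a point $\theta_l$ with $q'+h\theta_lf\in\cB'$ in each interval which contains one. Let $p$ be a real polynomial of degree $D=\Oo(t)$ with $|p(\theta_l)|\le1$ for all $l$. The set $\{|p|\le1\}$ has at most $2D$ endpoints, so it fills a proportion $1-2\eta$ of $[-\theta_0,\theta_0]$. The Remez inequality gives $\sup|p|\le e^{C\sqrt\eta D}\le e^{\eps t}$ for small $\eta$. (This discrete use of the inequality is due to Yomdin \cite{Yo}.)

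By the Hahn--Banach theorem and \eqref{eq:poly}, up to a negligible error,
\[
A(\lambda)=\sum_lc_l(\lambda)W_{q'+h\theta_lf}(\lambda),\qquad\sum_l|c_l(\lambda)|\le Ce^{2\eps t}.
\]
By Proposition \ref{p:rank}, $A(\lambda)$ is within $e^{(3\eps-\alpha)t}$ of an operator of rank at most $k(\lambda)$, where $\int k\,d\lambda\le t^5r^{1+\delta-10\eps}$. Applying the Cauchy--Schwarz inequality to the largest singular values,
\[
\langle\|A\|_2^2\rangle\le\langle k\rangle^{1/2}\langle\|A\|_4^4\rangle^{1/2}+e^{(6\eps-2\alpha)t}.
\]
The last term is $o(V/t^2)$. So \eqref{eq:reg} gives
\[
\int k\,d\lambda\ge ct^{-4}h^{-1-\delta+3\eps}\ge ct^{-4}r^{1+\delta-5\eps},
\]
which is a contradiction.
\end{proof}

\begin{prop}\label{p:prob}
For every datum and every sufficiently large $K$, there is $r_0$ with the following property. If $r\ge r_0$ and $K_{j_1}=K$, then
\[
\PP\big(q\in\cQ,\ N(\alpha,r)\le r^{1+\delta-10\eps}\big)\le C'(\log r)^{-2},
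\]
where $C'$ depends only on the datum, on $\eps_0$, and on the $K_j$ at the levels used in $f$.
\end{prop}

\begin{proof}
Put $1/h_k=r^{1-\eps}t^{4k}$ for $0\le k\le k_1:=\lfloor\eps\log r/(5\log t)\rfloor$. Let $\cB''$ be the set of $q'\in\cB'$ which are $h_k$-regular for all these $k$. By Propositions \ref{p:res} and \ref{p:reg} and by \eqref{eq:tv}, the probability in question is at most $\PP(\cB'')+C'r^{-\eps/4}$.

Fix a line $\zeta\mapsto q'+\zeta f$ in the space of coefficients. Let $U_k$ be the union of the intervals of radius $\theta_0h_k$ centred at those $\zeta$ which give points of $\cB''$. A disjoint subfamily of these intervals has total length at least $|U_k|/3$. In each of them, Lemma \ref{l:por} provides subintervals which miss $\cB'$, and their middle thirds miss $U_{k+1}$. Hence
\[
|U_{k+1}|\le(1-\eta/9)|U_k| .
\]
By Fubini's theorem, $\PP(\cB'')\le C'(1-\eta/9)^{k_1}$. This is at most $C'(\log r)^{-2}$ for large $r$.
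\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}, part (iii)]
Enumerate the data. Choose $K_j^*\to\infty$ so slowly that, for large $r$, we have $r\ge r_0$ for each of the first $K^*_{j_1}$ data and each $K\le K^*_{j_1}$ to which Proposition \ref{p:prob} applies. Since $K_j\to\infty$, the proposition then applies to any fixed datum for all large $r$.

Take $r=2^k$ and apply the Borel--Cantelli lemma. Almost surely, for every datum with $q\in\cQ$,
\[
\liminf_{r\to\infty}\frac{\log N(\alpha,r)}{\log r}\ge1+\delta-10\eps .
\]
Given a real $\alpha>\gc/2$, apply Lemma \ref{l:data} to the measures $\nu_s$, with rational depths increasing to $\alpha$. By \eqref{eq:par} and the continuity of $m$, we can make $\delta-10\eps$ as close to $m(\alpha)$ as we like. The matching upper bound follows from (ii).
\end{proof}

\appendix
\section{Approximation by functions on the surface}

Let $\pi:\cK\to X$ be the projection. A function or measure on $\cK$ is \emph{even} if it is invariant under $v\mapsto-v$.

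\begin{lem}\label{l:base}
Let $\Phi\in C(\cK)$ be even, and let $\eps>0$. There is a continuous function $u$ on $X$ such that $|\int(u\circ\pi-\Phi)\,d\nu|\le\eps$ for all invariant probability measures $\nu$.
\end{lem}

\begin{proof}
It suffices to show that the functions $u\circ\pi$, the coboundaries and the odd functions span a dense subspace of $C(\cK)$, since we can then take even parts. By the Hahn--Banach theorem, we must show that an invariant even signed measure $\sigma$ on $\cK$ with $\pi_*\sigma=0$ vanishes.

Suppose that $\sigma$ is nonzero over a small strictly convex disc. There it is the product of arc length and a signed measure $\bar\sigma$ on unoriented chords. This measure annihilates the integrals along chords of all continuous functions supported in the disc. Choose a chord $c$ which is a Lebesgue point of $d\bar\sigma/d|\bar\sigma|$ and satisfies $\rho^{-3}|\bar\sigma|(B(c,\rho))\to\infty$ as $\rho\to0$. Almost every chord has both properties. Use Fermi coordinates $(s,n)$ along $c$, and label nearby chords by their position and slope $z\in\RR^2$ at $s=0$. The chord $z$ is
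\[
n=z\cdot e(s)+\Oo(|z|^2),\qquad\det(e,e')=1 .
\]

Choose $\rho_k\to0$ at which $\rho^{-3}|\bar\sigma|(B(c,\rho))$ exceeds its values at all larger $\rho$. Dilate by $1/\rho_k$ and normalize the mass of the closed unit ball. Up to a sign, a subsequence converges to a nonzero positive measure $\sigma_0$ on $\RR^2$ with $\sigma_0(B(0,R))\le R^3$ for $R\ge1$.

Let $a\in C_c^\infty$ be supported near $s=0$, and let $\hat b\in C_c^\infty(\RR\setminus0)$. Test $\bar\sigma$ against $a(s)\,b(n/\rho_k-z_1\cdot e(s))$, multiplied by a fixed cutoff in $n$. All moments of $b$ vanish. So the integral of this function along a chord at distance $\rho\geq\rho_k$ from $c$ is $\Oo((\rho_k/\rho)^\infty)$. Passing to the limit,
\[
\int\psi(z-z_1)\,d\sigma_0(z)=0\ \text{ for all }z_1,\qquad\psi(z)=\int a(s)\,b(z\cdot e(s))\,ds .
\]
The function $\psi$ is Schwartz, and $\hat\psi(ke(s))$ is a constant multiple of $a(s)\hat b(k)/|k|$. Hence $\hat\sigma_0$ vanishes on an open cone. By \cite[Lemma 8.4.17]{Ho}, the analytic wave front set of $\sigma_0$ contains no covector in that cone.

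On the other hand, fix a trapped chord and a small $\rho$. Consider the trapped chords whose two limit points begin with the same words $w_\pm$ as those of the given chord, where $J(w_\pm)$ is comparable to $1/\rho$. By bounded distortion, they form a set of diameter $\Oo(\rho)$ at distance at least $c\rho$ from the other trapped chords. Taking Hausdorff limits, we see that $\supp\sigma_0$ has a nonempty compact relatively open subset. Every linear function attains its maximum on that subset. So $\supp\sigma_0$ has exterior normals in every direction. By \cite[Theorem 8.5.6]{Ho} these normals belong to the analytic wave front set, which is a contradiction.
\end{proof}

\end{document}
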